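\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\DL}{\textnormal{DL}}
\newcommand{\Ker}{\textnormal{Ker}}
\newcommand{\Fol}{\textnormal{F\o l}}

\begin{document}

\title[An amenable torsion group of dimension one]{An amenable torsion group of asymptotic dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F69 (primary); 20F50, 20F67, 20J05, 43A07 (secondary)}

\begin{abstract}
We construct infinite, finitely generated, amenable torsion groups of asymptotic dimension one. Every non-elementary cubulated hyperbolic group has such a quotient. It follows that an amenable group of finite asymptotic dimension, or of rational homological dimension one, need not be elementary amenable. Like the lamplighter groups, our examples carry a Lipschitz height function whose slabs fall into finite pieces, yet none of their subgroups maps onto $\Z$.
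\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-trivial finite group. The position of the lamplighter defines a height function $F\wr\Z\to\Z$, and each slab $\{a\le\text{height}\le b\}$ in the Cayley graph is a union of finite components of equal size. This has two coarse consequences. Thick slabs provide F\o lner sets, so the group is amenable. Colouring thick slabs alternately shows that it has asymptotic dimension one.

We recall the second notion. A subset of a metric space is \emph{$r$-connected} if any two of its points are joined, within the subset, by a finite sequence with steps of length at most $r$. An infinite finitely generated group has \emph{asymptotic dimension one} if, for every $r$, it can be coloured with two colours so that the monochromatic $r$-connected subsets have bounded diameter.

Eskin, Fisher and Whyte \cite{EFW} proved that a group quasi-isometric to $F\wr\Z$ virtually acts properly and cocompactly on a Diestel-Leader graph $\DL(n,n)$. Cornulier, Fisher and Kashyap \cite{CFK} described the cocompact lattices in the isometry groups of these graphs, the \emph{cross-wired lamplighters}. They need not be commensurable to wreath products, but they retain the feature described above: up to index two, each is an extension of a locally finite group by $\Z$.

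How much of the geometry is needed to force this algebraic structure? Every finitely generated (locally finite)-by-$\Z$ group is amenable and has asymptotic dimension one \cite{DS}. A converse, up to finite index, would make this entire class quasi-isometrically rigid. There is some evidence for one. Finitely presented groups of asymptotic dimension one are virtually free \cite{FW,Gentimis}. Also, the standard amenable groups that are not elementary amenable \cite{Grigorchuk,BV,JM} contain direct products of arbitrarily many infinite finitely generated groups, and so have infinite asymptotic dimension (compare \cite{Smith}). We show that the converse is false.

\begin{theorem}\label{main}
Let $G$ be a non-elementary hyperbolic group acting properly and cocompactly on a CAT(0) cube complex, for instance the free group of rank two. Then $G$ has an infinite quotient $\Gamma$ such that
\begin{enumerate}[(a)]
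\item $\Gamma$ is amenable and has asymptotic dimension one;
\item every element of $\Gamma$ has finite order;
\item $\Gamma$ is residually finite and lacunary hyperbolic.
\end{enumerate}
The kernel of $G\to\Gamma$ can be chosen inside any given finite index subgroup of $G$. The quotients with these properties fall into uncountably many quasi-isometry classes.
\end{theorem}

Here \emph{lacunary hyperbolic} means that some asymptotic cone is a real tree \cite{OOS}. Finitely generated elementary amenable torsion groups are finite \cite{Chou}, so $\Gamma$ is not elementary amenable. To our knowledge, these are the first amenable groups of finite asymptotic dimension that are not elementary amenable, and the first infinite finitely generated torsion groups of asymptotic dimension one.

The examples have a homological consequence. Bridson and Kropholler \cite{BK} showed that elementary amenable groups of homological dimension one are colimits of groups of cohomological dimension one. Over $\Q$, this does not extend to all groups, or even to amenable ones.

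\begin{cor}\label{hd}
There is a finitely generated amenable group of homological dimension one over $\Q$ that is neither elementary amenable nor a filtered colimit of groups of cohomological dimension at most one over $\Q$.
\end{cor}

The closest earlier construction is due to Olshanskii, Osin and Sapir \cite{OOS}. They obtain (locally finite)-by-$\Z$ lacunary hyperbolic groups by making thicker and thicker slabs of one fixed homomorphism to $\Z$ finite. Our main observation is that the homomorphism need not survive. F\o lner sets and a colouring at scale $r$ only require that one slab subgroup be finite and that the height be remembered \emph{modulo a large integer}. The latter information lives in a finite quotient. We can therefore kill the homomorphism, and at the next scale use a new one, defined on a finite index subgroup.

That a new one is always available comes from the theory of special cube complexes of Haglund and Wise \cite{HW}, Wise \cite{Wise}, and Agol, Groves and Manning \cite{AGM1,Agol,AGM2}. Building torsion groups through a sequence of large quotients, while preserving finite quotients, is an idea found in work of Olshanskii and Osin \cite{OO}.

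We do not settle the following questions.

\begin{question}~
\begin{enumerate}
\item Is one of the groups in Theorem \ref{main} quasi-isometric to a (locally finite)-by-$\Z$ group? If so, neither elementary amenability nor being a torsion group would be a quasi-isometry invariant.
\item Is there an infinite finitely generated simple amenable group of asymptotic dimension one? Our colourings depend on finite quotients.
\item Is a torsion-free finitely generated amenable group of finite asymptotic dimension elementary amenable?
\end{enumerate}
\end{question}

Section \ref{proofs} collects the results we use on Dehn fillings and proves Theorem \ref{main}. Section \ref{comments} proves Corollary \ref{hd} and constructs a global height function on $\Gamma$.

\section{Heights and fillings}\label{proofs}

\subsection{Preliminary remarks}
Groups carry left-invariant word metrics defined by finite symmetric generating sets, and a quotient is given the image generating set. A hyperbolic group is \emph{elementary} if it is finite or virtually infinite cyclic.

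A cube complex is \emph{special} if it is $A$-special in the sense of \cite{HW}. Its hyperplanes are then embedded and two-sided. Consider the right-angled Artin group with one generator for each hyperplane, in which two generators commute when the hyperplanes cross. Labelling each edge by its hyperplane defines a local isometry to the Salvetti complex of this group. A group is \emph{virtually special} if some finite index subgroup is the fundamental group of a compact special cube complex. By Agol's theorem \cite{Agol}, the group $G$ of Theorem \ref{main} is virtually special.

The \emph{height} of a subgroup $H$ of $G$ is the largest number of distinct cosets $g_iH$ for which $\bigcap_i g_iHg_i^{-1}$ is infinite. It is zero exactly when $H$ is finite. It is finite when $G$ is hyperbolic and $H$ is quasiconvex \cite{GMRS}. (This standard term is unrelated to the height functions discussed elsewhere in the paper.)

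Let $\mathcal P=\{P_1,\dots,P_m\}$ be infinite quasiconvex subgroups of a hyperbolic group $G$. The family is \emph{almost malnormal} if $P_i\cap gP_jg^{-1}$ is finite unless $i=j$ and $g\in P_i$. In that case $G$ is hyperbolic relative to $\mathcal P$ \cite{Bowditch}. A \emph{filling} along $\mathcal P$ is the quotient of $G$ by the normal closure of subgroups $K_i\lhd P_i$.

We say that a property holds for all \emph{deep} fillings if there are finite index subgroups $\dot P_i\le P_i$ such that it holds whenever each $K_i$ is a finite index normal subgroup of $P_i$ contained in $\dot P_i$. Finitely many such properties can be arranged at once. If $G$ is residually finite, deep fillings are \emph{sufficiently long}, meaning that the $K_i$ avoid any prescribed finite set of non-trivial elements.

\begin{theorem}\label{tools}
Let $G$ be a virtually special hyperbolic group.
\begin{enumerate}
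\item \textnormal{(Haglund--Wise \cite{HW})} Every quasiconvex subgroup of $G$ is an intersection of finite index subgroups. In particular $G$ is residually finite.
\item \textnormal{(Wise's malnormal special quotient theorem \cite{Wise,AGM2})} All deep fillings along an almost malnormal family are hyperbolic and virtually special.
\item \textnormal{(Agol--Groves--Manning \cite[Appendix A]{Agol}, extending \cite{AGM1})} Let $H$ be an infinite quasiconvex subgroup. There is an almost malnormal family, each member of which is commensurable with a subgroup of a conjugate of $H$, such that in all deep fillings the image of $H$ is quasiconvex and has smaller height than $H$.
\item \textnormal{(Osin \cite{Osin1,Osin2})} If $G$ is non-elementary, all deep fillings along an almost malnormal family of infinite index subgroups are non-elementary.
\end{enumerate}
\end{theorem}

We explain how the last two statements are read from the sources.

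In (3), the family is the peripheral structure induced by $H$. It consists of the commensurators of the minimal infinite intersections of conjugates of $H$, taken up to conjugacy. The result is proved there for all sufficiently long, peripherally finite $H$-fillings. Being an $H$-filling asks that $gK_ig^{-1}\le H$ whenever $H\cap gP_ig^{-1}$ is infinite. For this family, such an intersection has finite index in $gP_ig^{-1}$, and it occurs for only finitely many double cosets $HgP_i$. So deep fillings are $H$-fillings.

For (4), by \cite{Osin1} the peripheral structure can be enlarged twice, by infinite virtually cyclic subgroups $E_1$ and $E_2$. Take the trivial filling kernel in each of these. By the Dehn filling theorem \cite{Osin2}, for sufficiently long fillings $E_1$ and $E_2$ embed in the quotient as distinct members of a peripheral structure. The quotient then has two infinite subgroups with finite intersection, so it is not elementary.

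The next proposition is a form of Wise's special quotient theorem \cite{Wise}, obtained by the induction of \cite[Appendix A]{Agol}. We give the argument because we need the quotient to be non-elementary.

\begin{prop}\label{kill}
Let $G$ be a non-elementary virtually special hyperbolic group. Let $H$ be a quasiconvex subgroup of infinite index, and $N$ a normal subgroup of finite index. Then there is a surjection $\pi:G\to\bar G$ onto a non-elementary virtually special hyperbolic group such that $\Ker(\pi)\le N$ and $\pi(H)$ is finite.
\end{prop}

\begin{proof}
We use induction on the height $n$ of $H$. If $n=0$, take the identity map. Suppose $n\ge1$. By Theorem \ref{tools}(1), we may shrink $N$ so that $[G:HN]>n$.

Take the family given by Theorem \ref{tools}(3); its members have infinite index in $G$. Choose a filling $\pi_1:G\to G_1$ along it that is deep enough for (2), (3) and (4), and whose filling kernels lie in $N$. Then $G_1$ is non-elementary, hyperbolic and virtually special, and $\Ker(\pi_1)\le N$. The subgroup $\pi_1(H)$ is quasiconvex of height less than $n$.

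The index of $\pi_1(H)$ in $G_1$ is at least $[G:HN]>n$. In an infinite group, a subgroup of finite index has height equal to its index. Hence $\pi_1(H)$ has infinite index. Now apply the induction hypothesis to $G_1$, $\pi_1(H)$ and $\pi_1(N)$, and compose the two maps.
\end{proof}

\subsection{Periodic height functions}
We need a virtual homomorphism to $\Z$ whose slabs can be made finite by Proposition \ref{kill}. An arbitrary one will not do, since its kernel might be finitely generated. We take one that is dual to a hyperplane. The first half of the proof below is a known argument; compare \cite{Bregman}.

\begin{lemma}\label{hyperplane}
Let $G$ be an infinite virtually special hyperbolic group. There are a finite index subgroup $\Delta\le G$ and a surjection $\phi:\Delta\to\Z$ such that every finite subset of $\Ker(\phi)$ lies in a subgroup of $\Ker(\phi)$ that is quasiconvex in $G$.
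\end{lemma}

\begin{proof}
Let $\Delta=\pi_1(C)$ have finite index in $G$, where $C$ is compact, connected and special. We first show that some hyperplane does not separate $C$.

Suppose that they all do. As $\Delta\ne1$, there is a closed edge path of positive length that lifts to a geodesic in the universal cover $\tilde C$. Because of the local isometry to the Salvetti complex, this path spells a geodesic word in the Artin group. It crosses each hyperplane an even number of times. Choose a shortest subpath with at least two edges whose first and last edges are dual to the same hyperplane $Y$. The edges in between are dual to distinct hyperplanes, all different from $Y$. Each of these hyperplanes separates the midpoints of the first and last edges, and therefore crosses $Y$. Since $Y$ separates, the first and last edges cross it in opposite directions. The subpath thus spells $ywy^{-1}$, where $y$ commutes with $w$. This word is not geodesic, a contradiction.

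Let $Y$ be a non-separating hyperplane, and let $\phi:\Delta\to\Z$ count signed crossings with $Y$. Then $\phi$ is onto. The corresponding infinite cyclic cover of $C$ is a bi-infinite chain of copies of $C$ cut along $Y$, with consecutive copies meeting along lifts $Y_j$ ($j\in\Z$) of $Y$. Let $C_n$ be the union of the cubes lying strictly between $Y_{-n}$ and $Y_n$. This is a compact connected subcomplex.

A component of the preimage of $C_n$ in $\tilde C$ is an intersection of combinatorial half-spaces, so it is convex. Its stabilizer $\pi_1(C_n)$ acts cocompactly on it, and is therefore quasiconvex in $\Delta$ and in $G$. The increasing union of the subgroups $\pi_1(C_n)$ is $\Ker(\phi)$.
\end{proof}

The following proposition is the main step. It gives two conditions on a quotient that together produce the geometry of a lamplighter at one scale. The homomorphism $\phi$ is not required to descend to the quotient.

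\begin{prop}\label{scale}
Let $G$ be an infinite virtually special hyperbolic group with generating set $S$, and let $r\ge1$ be an integer. There are a quasiconvex subgroup $H$ of infinite index and a normal subgroup $N$ of finite index with the following property. If $\pi:G\to\Gamma$ is a surjection such that $\Ker(\pi)\le N$ and $\pi(H)$ is finite, then:
\begin{enumerate}[(a)]
\item there are a constant $D$ and a $1$-Lipschitz map $u:\Gamma\to\R/2r\Z$, invariant under left multiplication by $\pi(N)$, such that every $r$-connected subset of $\Gamma$ that $u$ maps into a half-open arc of length $r$ has at most $D$ elements;
\item there is a non-zero finitely supported function $\mu:\Gamma\to[0,\infty)$ whose right translates satisfy
\[\|\mu\cdot\pi(s)-\mu\|_1\le\frac4r\,\|\mu\|_1\qquad\text{for all }s\in S.\]
\end{enumerate}
\end{prop}

\begin{proof}
Take $\phi:\Delta\to\Z$ from Lemma \ref{hyperplane} and put $K=\Ker(\phi)$. Choose $t\in\Delta$ with $\phi(t)=1$, and a set $R$ of representatives for the cosets $\Delta g$. Each $g\in G$ can be written uniquely as $\kappa t^j\rho$ with $\kappa\in K$, $j\in\Z$ and $\rho\in R$. Put $h(g)=j$. Then
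\begin{equation}\label{equiv}
h(\delta g)=\phi(\delta)+h(g)\qquad(\delta\in\Delta,\ g\in G).
\end{equation}
Hence $h$ is $\lambda$-Lipschitz for any integer $\lambda\ge1$ that bounds the finitely many numbers $|h(\rho s)|$, with $\rho\in R$ and $s\in S$. Fix such a $\lambda$ and set
\[\ell=\lambda r,\qquad F=\{t^j\rho:\ 0\le j<\ell,\ \rho\in R\}.\]
The slab $\Sigma=\{0\le h<\ell\}$ is the disjoint union of the cosets $Kf$, for $f\in F$.

Let $B_r$ be the ball of radius $r$ about the identity. By Lemma \ref{hyperplane}, the finite set $K\cap FB_rF^{-1}$ lies in a quasiconvex subgroup $H\le K$. This subgroup has infinite index in $G$, because $K$ does. By the choice of $H$,
\begin{equation}\label{near}
d(\kappa f,\kappa'f')\le r\ \Longrightarrow\ \kappa H=\kappa'H\qquad(\kappa,\kappa'\in K,\ f,f'\in F).
\end{equation}
In particular, every $r$-connected subset of $\Sigma$ lies in a set of the form $\kappa HF$. Let $N$ be a finite index normal subgroup of $G$ contained in $\phi^{-1}(2\ell\Z)$, and let $\pi$ be as in the statement.

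We prove (a). By \eqref{equiv}, the residue of $h$ modulo $2\ell$ is invariant under left multiplication by $N$. Since $\Ker(\pi)\le N$, the formula
\[u(\pi(g))=h(g)/\lambda \pmod{2r}\]
defines a $\pi(N)$-invariant map on $\Gamma$. It is $1$-Lipschitz because edges of $\Gamma$ lift to edges of $G$.

Let $E\subset\Gamma$ be $r$-connected, with $u(E)$ in a half-open arc of length $r$. Lifting sequences from a base point gives an $r$-connected set $\tilde E\subset G$ with $\pi(\tilde E)=E$. The values of $h$ on $\tilde E$ lie in a union of blocks of $\ell$ consecutive integers, and distinct blocks are at distance at least $\ell+1$. A step of length at most $r$ changes $h$ by at most $\ell$. So $h(\tilde E)$ lies in a single block, that is, $\tilde E\subset t^j\Sigma$ for some $j$. It follows that $\tilde E\subset t^j\kappa HF$ for some $\kappa\in K$. Therefore $E$ has at most $D=|\pi(H)|\,|F|$ elements.

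We prove (b). Let
\[\mu=\sum_{f\in F}\mathbf 1_{\pi(Hf)},\qquad\text{so that}\quad\|\mu\|_1=\ell\,|R|\,|\pi(H)|.\]
Fix $s\in S$. The translate $\mu\cdot\pi(s)$ is the sum of the functions $\mathbf 1_{\pi(Hfs)}$. If $\lambda\le h(f)<\ell-\lambda$, then $fs\in\Sigma$, so $fs=\kappa f'$ with $\kappa\in K$ and $f'\in F$. By \eqref{near} we have $\kappa\in H$, and hence $Hfs=Hf'$. The assignment $f\mapsto f'$ is injective, because the cosets $Kf$ are distinct. It is defined for all but at most $2\lambda|R|$ elements of $F$. After cancellation, at most $2\lambda|R|$ terms remain in each of the two sums. Thus
\[\|\mu\cdot\pi(s)-\mu\|_1\le4\lambda\,|R|\,|\pi(H)|=\frac4r\,\|\mu\|_1.\qedhere\]
\end{proof}

\subsection{Proof of the theorem}\label{tower}

\begin{proof}
Enumerate the elements of $G$ as $g_1,g_2,\dots$. Let $M_1$ be a finite index normal subgroup of $G_1=G$ contained in the given finite index subgroup. We construct surjections
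\[G_1\to G_2\to G_3\to\cdots\]
between non-elementary virtually special hyperbolic groups, together with finite index normal subgroups $N_k\le M_k$ of $G_k$.

Suppose that $G_k$ and $M_k$ are given, and that the Cayley graph of $G_k$ is $\delta_k$-hyperbolic, with $\delta_k\ge1$. Apply Proposition \ref{scale} to $G_k$ with $r=k$. We get a quasiconvex subgroup $H_k$ of infinite index and a finite index normal subgroup $N_k'$. By residual finiteness, choose a finite index normal subgroup $N_k\le M_k\cap N_k'$ with no non-trivial element of length at most $2k\delta_k$.

Now apply Proposition \ref{kill} twice. First apply it to $H_k$ and $N_k$. Then, in the resulting quotient, apply it to the cyclic group generated by the image of $g_k$ and to the image of $N_k$. This is allowed because cyclic subgroups of a non-elementary hyperbolic group are quasiconvex and have infinite index. The composition is a surjection $G_k\to G_{k+1}$ such that
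\begin{itemize}
\item $G_{k+1}$ is non-elementary, hyperbolic and virtually special;
\item the kernel lies in $N_k$;
\item the images of $H_k$ and $\langle g_k\rangle$ in $G_{k+1}$ are finite.
\end{itemize}
Let $M_{k+1}$ be the image of $N_k$. This completes the inductive step.

Let $\Gamma$ be the direct limit, with quotient maps $\pi_k:G_k\to\Gamma$. The preimage of $N_{k+1}$ in $G_k$ lies in $N_k$. By induction, so does the preimage of $N_j$ for every $j>k$. An element of $\Ker(\pi_k)$ becomes trivial in some $G_j$, so
\begin{equation}\label{kernel}
\Ker(\pi_k)\le N_k\qquad\text{for every }k.
\end{equation}
In particular the kernel of $G\to\Gamma$ lies in the given subgroup. Also $\pi_k$ is injective on the ball of radius $k\delta_k$. This ball has more than $k$ elements, so $\Gamma$ is infinite.

The group $\pi_k(H_k)$ is finite. Together with \eqref{kernel}, this shows that Proposition \ref{scale} applies to $\pi_k$ for every $k$. The functions in part (b) of that proposition verify Reiter's condition, so $\Gamma$ is amenable. Part (a) gives maps $u_k:\Gamma\to\R/2k\Z$ and constants $D_k$. Colour $\gamma\in\Gamma$ according to whether $u_k(\gamma)$ lies in $[0,k)$ or in $[k,2k)$. A monochromatic $k$-connected set has at most $D_k$ elements, and hence diameter at most $kD_k$. So $\Gamma$ has asymptotic dimension one. This proves (a).

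The image of $g_k$ has finite order in $G_{k+1}$, which proves (b).

A non-trivial element of $\Gamma$ of length at most $k$ lifts to a non-trivial element of $G_k$ of the same length. This lift is not in $N_k$. By \eqref{kernel}, the finite group $G_k/N_k$ is a quotient of $\Gamma$, and the element survives in it. Thus $\Gamma$ is residually finite. A direct limit of $\delta_k$-hyperbolic groups along surjections that are injective on balls of radius $r_k$, with $\delta_k=o(r_k)$, is lacunary hyperbolic \cite[Theorem 1.1]{OOS}. This applies with $r_k=k\delta_k$ and proves (c).

It remains to count quasi-isometry classes. For an amenable group $\Lambda$, let $\Fol_\Lambda(n)$ be the least size of a non-empty finite set $E$ whose edge boundary satisfies $|\partial E|\le|E|/n$. If $\Gamma$ and $\Lambda$ are quasi-isometric, there is an integer $C$ such that $\Fol_\Gamma(n)\le C\,\Fol_\Lambda(Cn)$ for all $n$.

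Let $\Lambda_1,\Lambda_2,\dots$ be any sequence of finitely generated amenable groups. The group $G_k$ is not amenable, so there is $n_k$ such that $|\partial E|>|E|/n_k$ for every non-empty finite $E\subset G_k$. Put
\[m_k=k\max_{i\le k}\Fol_{\Lambda_i}(kn_k).\]
At step $k$ of the construction, require in addition that $N_k$ have no non-trivial element of length at most $2m_k+2$. Every connected subset of $\Gamma$ with at most $m_k$ elements then lifts bijectively to $G_k$, together with its edge boundary. Applying this to the components of a set, we get $\Fol_\Gamma(n_k)>m_k$ for all $k$. Hence $\Gamma$ is not quasi-isometric to any $\Lambda_i$. No countable list can therefore contain all the quasi-isometry classes.
\end{proof}

\section{Consequences and further comments}\label{comments}

In this section $\Gamma$ is a group constructed in \S\ref{tower}, and we keep the notation used there.

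\subsection{Homological dimension}

\begin{proof}[Proof of Corollary \ref{hd}]
Let $M$ be a $\Q\Gamma$-module and let $n\ge2$. We show that $H_n(\Gamma;M)=0$.

Let $C_*$ be the standard free resolution of $\Q$, spanned by the tuples $(\gamma_0,\dots,\gamma_j)$ of elements of $\Gamma$. Let $C^k_*$ be the subcomplex spanned by the tuples of diameter at most $k$. Every class in $H_n(\Gamma;M)$ comes from $H_n(C^k_*\otimes_\Gamma M)$ for some $k$. Put $\Gamma'=\pi_k(N_k)$. Since $\Gamma'$ has finite index, averaging over cosets splits the chain map $C^k_*\otimes_{\Gamma'}M\to C^k_*\otimes_\Gamma M$. It is therefore enough to show that the map
\begin{equation}\label{zero}
H_n(C^k_*\otimes_{\Gamma'}M)\to H_n(\Gamma';M)
\end{equation}
is zero.

The colouring defined by $u_k$ is $\Gamma'$-invariant. Let $X$ be the graph whose vertices are the maximal monochromatic $k$-connected sets, two of them being adjacent when they are at distance at most $k$. Adjacent vertices have different colours, and every vertex is a finite subset of $\Gamma$. So $\Gamma'$ acts on $X$ without inversions and with finite stabilizers. The simplicial chain complex $C_*(X;\Q)$ thus consists of projective $\Q\Gamma'$-modules, in degrees $0$ and $1$.

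A tuple of diameter at most $k$ meets at most one vertex of each colour. Sending each element of $\Gamma$ to the vertex containing it therefore defines a $\Gamma'$-equivariant chain map $C^k_*\to C_*(X;\Q)$. By projectivity, there is also an equivariant chain map $C_*(X;\Q)\to C_*$ that preserves the augmentation. The complex $C^k_*$ is free and $C_*$ is a resolution, so the composition is chain homotopic to the inclusion. The composition vanishes in degrees at least two, and so \eqref{zero} is zero.

The homological dimension of $\Gamma$ is not zero. Otherwise the finitely presented $\Q\Gamma$-module $\Q$ would be flat, hence projective, and $\Gamma$ would be finite. We have already noted that $\Gamma$ is not elementary amenable.

Finally, suppose that $\Gamma$ is a filtered colimit of groups of cohomological dimension at most one over $\Q$. Choose $k$ so large that the generators of $G_k$ and their pairwise products all have finite order. Since $G_k$ is finitely presented, $\pi_k$ factors through some term $\Lambda$ of the system. By Dunwoody's theorem \cite{Dunwoody}, $\Lambda$ acts on a tree with finite stabilizers. By Serre's fixed point criterion \cite[I.6.5]{Serre}, the image of $G_k$ fixes a point of this tree, so it is finite. This image maps onto the infinite group $\Gamma$, a contradiction.
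\end{proof}

\subsection{A global height function}
The periodic heights $u_k$ can be combined into one function whose slabs have the finiteness property seen in Diestel-Leader graphs.

\begin{prop}\label{global}
There is a $1$-Lipschitz function $b:\Gamma\to\R$ such that, for every $r$, the $r$-connected subsets of the slabs $b^{-1}([a,a+r])$ have cardinality bounded independently of $a$.
\end{prop}

\begin{proof}
Let $f_k(\gamma)\in[0,k]$ be the distance from $u_k(\gamma)$ to $0$ in $\R/2k\Z$. This function is $1$-Lipschitz. Suppose that $E$ is $(k/4)$-connected and that $f_k$ oscillates by at most $k/4$ on $E$. Then $u_k(E)$ lies in the union of two arcs of length $k/4$. Either it lies in one of them, or the two arcs are within $k/4$ of each other. In both cases $u_k(E)$ lies in an arc of length at most $3k/4$, so $|E|\le D_k$.

Choose numbers $\epsilon_i>0$ and integers $k_i\ge4i$, in the order $\epsilon_1,k_1,\epsilon_2,k_2,\dots$, so that
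\[\sum_i\epsilon_i\le1,\qquad
\frac{\epsilon_ik_i}4\ge i+1+\sum_{j<i}\epsilon_jk_j,\qquad
iD_{k_i}\sum_{j>i}\epsilon_j\le1.\]
The function $b=\sum_i\epsilon_i\,(f_{k_i}-f_{k_i}(1))$ is well defined and $1$-Lipschitz.

Suppose that $b$ oscillates by at most $i$ on an $i$-connected set with more than $D_{k_i}$ elements. Pass to an $i$-connected subset $E$ with exactly $D_{k_i}+1$ elements; its diameter is at most $iD_{k_i}$. On $E$, the terms of $b$ with $j>i$ oscillate by at most $1$ in total, and those with $j<i$ by at most $\sum_{j<i}\epsilon_jk_j$. Hence $f_{k_i}$ oscillates by at most $k_i/4$ on $E$. This contradicts the first paragraph.
\end{proof}

In a cross-wired lamplighter, the height function is a homomorphism on a subgroup of index at most two. The role of our slab subgroups is played there by the finite groups $t^iLt^{-i}\cap t^jL't^{-j}$, in the notation of \cite[Theorem 1.1]{CFK}. Proposition \ref{global} shows that the homomorphism cannot be recovered from amenability and the finiteness of slabs alone.

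\begin{remark}
The group $\Gamma^n$ contains a product of $n$ geodesic lines, and asymptotic dimension is subadditive under products. So there are infinite finitely generated amenable torsion groups of every asymptotic dimension $n\ge1$.
\end{remark}

\begin{remark}
The passage through groups that are not virtually free cannot be avoided, even when $G$ is free. The proof of Corollary \ref{hd} shows that $G_k$ has no infinite virtually free quotient once $k$ is large. The splittings used from then on exist only in proper finite index subgroups, and this is why the construction needs special cube complexes.
\end{remark}

\end{document}
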